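\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gh}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

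\title[Flat-band ferromagnetism at positive temperature]{Ferromagnetism and Bloch's law at positive temperature in flat-band Hubbard models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hubbard interaction, projected on a half-filled flat band, is ferromagnetic at low positive temperature in dimensions $d\geq3$. The spontaneous magnetization obeys Bloch's $T^{d/2}$ law, with a stiffness given by the minimal quantum metric. We proceed by viewing the cost of twisting local magnetic fields as the energy of a resistor network. A Lee--Yang theorem and Julia's lemma show that removing a field changes this network almost as in classical circuit theory, which leads to an infrared bound. Our results cover every isolated connected band, topological or not, provided that the repulsion satisfies the uniform pairing condition. For attractive interactions they give superconducting long-range order.
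\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Flat bands are among the few situations where the ferromagnetism of itinerant electrons is understood rigorously. Mielke and Tasaki proved that a Hubbard model whose lowest band is flat, half-filled and connected has only fully polarized ground states~\cite{Mielke-91,Tasaki-92,MieTas-93,Mielke-93}. Flat bands also carry the magnetic moment in Lieb's ferrimagnets~\cite{Lieb-89}. These are zero-temperature theorems. In three dimensions the order is expected to survive at positive temperature. Tasaki raised this question in~\cite[Sec.~2]{Tasaki-96}, and expected it to be much harder than the corresponding one for the Heisenberg ferromagnet.

The latter was settled only recently. Reflection positivity in space, the standard route to infrared bounds~\cite{DysLieSim-78}, fails for the quantum ferromagnet~\cite{Speer-85}. Its low-temperature free energy was found in~\cite{CorGiuSei-15}, while spontaneous magnetization and Bloch's law were obtained in the preprints~\cite{OpenAI-a,OpenAI-b}. These works concern localized spins with a positive random-loop representation~\cite{Toth-93}. For the half-filled Hubbard model at strong coupling, antiferromagnetic order at positive temperature in $d\geq4$ appears in~\cite{Neel-26}. We know of no positive-temperature ordering theorem for flat-band ferromagnets.

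In this paper we answer the question in the \emph{flat-band limit}, where the gap to the other bands is infinite and the interaction is projected on the band. The resulting model is not a spin system. Charges fluctuate, the natural orbitals are neither orthogonal nor linearly independent, and there need not be any localized orthonormal basis. Its attractive version is the standard model of flat-band superconductivity~\cite{TovPeoTorHub-16,HerEtAl-22}.

\subsubsection*{The result}
Let $m(\beta)$ be the spontaneous magnetization at inverse temperature $\beta$, normalized so that saturation corresponds to $1$. For a group of $r$ flat bands in dimension $d\geq3$ we show that
\begin{equation}\label{eq:Bloch}
\boxed{m(\beta)=1-\frac{2\,\zeta(d/2)}{r\sqrt{\det\cD}}\,(4\pi\beta)^{-d/2}+o(\beta^{-d/2})}
\end{equation}
as $\beta\to\infty$. The matrix $\cD$ is proportional to the minimal quantum metric of the band, and $k\cdot\cD k$ is the long-wavelength energy of one magnon~\cite{HuhEtAl-22,HerEtAl-22}. We also prove long-range order in zero field.

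\subsubsection*{Strategy of proof: a resistor network}
We add local magnetic fields and tilt the $i$th one by a small angle $f_i$. To second order, the free energy relative to the untilted state is a classical Dirichlet form $\frac12\sum_{ij}C_{ij}(f_i-f_j)^2$ with $C_{ij}\geq0$. With strong fields everywhere, this network is transient and has conductances of order $\beta$. In a Gaussian theory, switching off a field would amount to eliminating a node, and effective resistances would not change. Our main observation (Proposition~\ref{prop:flow}) is that this remains true in the quantum model, up to a \emph{relative} error of order $\sqrt\delta$, where $\delta$ is the local density of magnons.

We remove the fields from the outside in, so that the errors are summable over scales, and obtain an infrared bound. Combined with the equation of motion of a magnon, this bound improves the estimate on $\delta$. A continuity argument closes the loop.

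We use spin-reflection positivity~\cite{Lieb-89} and a Lee--Yang theorem. Such theorems go back to~\cite{Asano-70,SuzFis-71} for quantum spins, and were extended to Hubbard models in~\cite{RayEtAl-26}. We need a version for time-ordered products with complex transverse fields, and we prove it by means of the contraction semigroup familiar from the sign problem~\cite{Wei-24}. Zero-freeness was combined with the Schwarz lemma in~\cite{BraEtAl-26} to bound spectral gaps. To our knowledge, pinned spins and stable polynomials also play a role in~\cite{OpenAI-a}. No result of these recent works is needed below.

\subsubsection*{Open problems}
We do not treat a finite gap to the other bands, nor nearly flat bands. Both positivity properties are then lost in general, so Tasaki's question in its original form is not settled here. Repulsions which violate the uniform pairing condition below are not covered either.

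\subsubsection*{Organization of the paper}
The results are stated in Section~\ref{sec:statements}. Section~\ref{sec:positivity} collects the positivity properties. The network is studied in Section~\ref{sec:network}, and the infrared bound is derived in Section~\ref{sec:IR}. Section~\ref{sec:proof} contains the proof of the main theorem. Two auxiliary proofs are given in the appendices.

\section{Flat-band ferromagnetism: statements}\label{sec:statements}

Let $P$ be an orthogonal projection on $\ell^2(\Z^d\times\{1,\dots,n_0\})$ which commutes with translations. Discarding the sites on which the band has no weight, we may suppose that $P(x,x)>0$ for all $x$. We assume that
\begin{itemize}
\item[(A1)] $|P(x,y)|\leq Ce^{-c|x-y|}$;
\item[(A2)] the graph formed by the pairs $\{x,y\}$ with $P(x,y)\neq0$ is connected.
\end{itemize}
Here $x-y\in\Z^d$ is the difference of the cells, and $|\cdot|$ is the supremum norm. Condition (A1) holds for any isolated group of bands of a finite-range hopping matrix. Condition (A2) is Mielke's irreducibility condition~\cite{Mielke-93}. The number of bands is $r=\sum_{x\in\rm cell}P(x,x)$.

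On the torus $X=(\Z/L\Z)^d\times\{1,\dots,n_0\}$ we use the projection $P_L(x,y)=\sum_{j\in\Z^d}P(x,y+Lj)$. Its range $\gh$ has dimension $N=rL^d$. We set
$$w_x=P_L(x,x),\qquad \phi_x=w_x^{-1/2}P_L\delta_x,\qquad\gamma_{xy}=\av{\phi_x,\phi_y}.$$
The $\phi_x$ are unit vectors with $\sum_xw_x|\phi_x\rangle\langle\phi_x|=1_\gh$. On the fermionic Fock space over $\gh\otimes\C^2$, with $n_\sigma(\phi)=c_\sigma^\dagger(\phi)c_\sigma(\phi)$, we consider
\begin{equation}\label{eq:H}
\boxed{H=\sum_{x\in X}w_x\big(n_\up(\phi_x)+n_\dn(\phi_x)-1\big)^2.}
\end{equation}

Up to a constant, $H$ is the compression to the band of
$$\sum_xU_x\,n_{x\up}n_{x\dn}-(N_\up+N_\dn),\qquad U_x=2/w_x.$$
The requirement that $U_xw_x$ be constant is the \emph{uniform pairing condition}~\cite{TovPeoTorHub-16}. The value of the constant only fixes the unit of energy, and the chemical potential is that of half filling. When all the sites are equivalent, $U_x$ is the usual uniform Hubbard repulsion. If $P$ is the spectral projection on the kernel of a hopping matrix $\mathfrak t\geq0$, then the Gibbs state of $H$ is the limit, in finite volume, of that of the Hubbard model with hopping $\lambda\mathfrak t$ as $\lambda\to\infty$.

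\begin{example}[Mielke's line graphs]
Take as sites the edges of the face-centred cubic lattice. Let $I$ be the unsigned vertex--edge incidence matrix and $\mathfrak t=I^*I$. Since $II^*\geq8$, the kernel of $\mathfrak t$ is isolated, and $P(x,x)=5/6$ by symmetry. Every $4$-cycle is the support of a vector of the kernel, and no proper subset of it is. Hence a $4$-cycle lies in one component of the graph in {\rm(A2)}, which is therefore connected.
\end{example}

Let $M=N_\up-N_\dn$. The pressure and the spontaneous magnetization are
$$\cP(\beta,b)=\lim_{L\to\infty}\frac1N\log\Tr e^{-\beta(H-bM)},\qquad m(\beta)=\frac1\beta\,\partial_b^+\cP(\beta,0).$$
The limit exists because $H$ and $M$ are exponentially decaying interactions on the Fock space of the whole lattice, where the other bands only contribute a constant factor. We define $\cD$ by
\begin{equation}\label{eq:D}
k\cdot\cD k=\frac1r\min_{\chi\ \rm periodic}\ \sum_{x\in\rm cell}\sum_y|P(x,y)|^2\big(k\cdot(x-y)+\chi_x-\chi_y\big)^2,
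\end{equation}
where $\chi$ is real. This is $2/r$ times the quantum metric, averaged over the Brillouin zone and minimized over the positions of the sites in the cell. By (A2), $\cD$ is positive definite.

\begin{theorem}[\textbf{Ferromagnetism and Bloch's law}]\label{thm:main}\mbox{}\\
Let $d\geq3$ and assume {\rm(A1)--(A2)}. There exists $\beta_0<\infty$ such that, for all $\beta\geq\beta_0$,
$$\boxed{m(\beta)>0\qquad\text{and}\qquad\liminf_{L\to\infty}\frac{\Tr\big[M^2e^{-\beta H}\big]}{N^2\,\Tr e^{-\beta H}}>0.}$$
Moreover, $m(\beta)$ satisfies~\eqref{eq:Bloch} as $\beta\to\infty$.
\end{theorem}

In the attractive model, the down spins occupy the time-reversed band $\overline\gh$. The Hamiltonian and the pair operator are
$$H_{\rm att}=N_\up+N_\dn-2\sum_xw_x\,n_\up(\phi_x)\,n_\dn(\overline{\phi_x}),\qquad\Delta=\sum_xw_x\,c_\dn(\overline{\phi_x})\,c_\up(\phi_x).$$

\begin{corollary}[\textbf{Flat-band superconductivity}]\mbox{}\\
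Under the same assumptions and for $\beta\geq\beta_0$, the Gibbs state of $H_{\rm att}$ satisfies $\liminf_{L\to\infty}N^{-2}\av{\Delta^\dagger\Delta}>0$.
\end{corollary}

\begin{proof}
The particle--hole transformation $c_\dn^\dagger(\xi)\mapsto c_\dn(\overline\xi)$ maps $H$ to $H_{\rm att}$ and $S^-_{\rm tot}$ to $\Delta$. By spin rotation invariance, $\av{S^+_{\rm tot}S^-_{\rm tot}}=\av{M^2}/2$.
\end{proof}

\section{Two positivity properties}\label{sec:positivity}

Below, $C$ and $c$ depend only on $P$. We take $\beta$ large, and then $L$ large depending on $\beta$. The set $B_R(o)$ consists of the sites at distance at most $R$ from $o$. By (A2) we can fix a periodic, connected, finite-range graph $\sim$ on whose edges $|\gamma_{xy}|\geq c$.

For a $2\times2$ matrix $k$, let $k_x$ act as $k$ when the orbital $\phi_x$ is singly occupied, and as $0$ when it is empty or doubly occupied. This defines the spin operators $S_x^\pm$, $\sigma^z_x$ and the projection $\Pi_x=1_x$. In particular $H=\sum_xw_x(1-\Pi_x)$. The magnon number at $x$ is $\nu_x=S_x^-S_x^+$, and
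\begin{equation}\label{eq:N}
\cN:=N-M=H+2\sum_xw_x\nu_x .
\end{equation}

We work with the family of Hamiltonians
$$H_{h,b}=H+b\cN+\sum_x(h_x+v_x)\nu_x,\qquad b\geq0,\quad h\in[0,h_0]^X.$$
Here $h_0=\frac12\min_xP(x,x)\leq w_x$, and $v=h_0\mathbf 1_{B_\beta(0)}$ is a permanent pinning field. We write $\av{\cdot}$ for the Gibbs state, $Z$ for its partition function, $m_x=\av{\sigma_x^z}$, and
\begin{gather*}
\av{A;y}_\tau=Z^{-1}\Tr\big[e^{-(\beta-\tau)H_{h,b}}A\,e^{-\tau H_{h,b}}S_y^+\big],\\
u_\tau(x,y)=\av{S_x^-;y}_\tau,\qquad G(x,y)=\int_0^\beta u_\tau(x,y)\,d\tau .
\end{gather*}
The kernels $u_\tau$ and $G$ are also viewed as bilinear forms. We fix
$$\delta=\beta^{-\frac d2+\frac1{100}},\qquad\tau_0=\beta^{1-\frac1{100d}}.$$
Our bootstrap hypothesis, which is proved for every $b\geq0$ in Section~\ref{sec:proof}, is
\begin{equation}\label{eq:Hb}\tag{H$_b$}
\av{\nu_x}\leq\delta\qquad\text{for all $x\in X$ and all $h\in[0,h_0]^X$.}
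\end{equation}

\subsection{Spin-reflection positivity}
Let $\cF$ be the spinless Fock space over $\gh$, with annihilation operators $a_x=a(\phi_x)$ and $n_x=a_x^\dagger a_x$. Counting down electrons and up holes, we identify our Hilbert space with $\cF\otimes\overline\cF$. Write $A^\sharp=A\otimes\overline A$. After absorbing a sign that depends only on the particle number,
$$S_x^+=a_x^\sharp,\qquad\nu_x=n_x^\sharp,\qquad\sigma^z_x=1-n_x\otimes1-1\otimes\overline{n_x},$$
and $\cN$ is the total number operator. By~\eqref{eq:N},
\begin{equation}\label{eq:Htensor}
H_{h,b}=(1+b)\cN-\sum_x(2w_x-h_x-v_x)\,n_x^\sharp,
\end{equation}
where $2w_x-h_x-v_x\geq0$.

\begin{lemma}[\textbf{Consequences of spin-reflection positivity}]\label{lem:RP}\mbox{}\\
The forms $(A,B)\mapsto\av{A\otimes\overline B}$ and $(A,B)\mapsto\av{A\otimes\overline B;y}_\tau$ are positive semi-definite. The matrix $u_\tau$ is symmetric and positive semi-definite, its entries are non-negative, and $\tau\mapsto u_\tau(f,f)$ is log-convex for real $f$. Under~\eqref{eq:Hb} we have $m_x\geq1-2\sqrt\delta$ and
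\begin{gather}
u_0(x,y)\leq\delta,\qquad u_\tau(x,y)\leq2\delta\quad(0\leq\tau\leq2\tau_0),\label{eq:short}\\
\big|u_\beta(x,y)-u_0(x,y)-|\gamma_{xy}|^2\big|\leq2|\gamma_{xy}|\sqrt\delta.\label{eq:jump}
\end{gather}
If in addition $b\leq1$, then $G(x,y)\geq c$ whenever $x=y$ or $x\sim y$.
\end{lemma}

\begin{proof}
By~\eqref{eq:Htensor} and Trotter's formula, $e^{-\tau H_{h,b}}$ is a limit of sums of operators $A^\sharp$. This proves the first claim and $u_\tau(x,y)\geq0$. The other properties of $u_\tau$ follow from the spectral decomposition of $H_{h,b}$.

The Cauchy--Schwarz inequality gives $|\av{A\otimes1}|\leq\av{A^\sharp}^{1/2}$. With $A=n_x$ this is the bound on $m_x$. Log-convexity gives $u_\tau(x,x)\leq\delta^{1-\tau/\beta}$, hence~\eqref{eq:short}. Expanding $u_\beta(x,y)=\av{(\gamma_{yx}-a_x^\dagger a_y)^\sharp}$ gives~\eqref{eq:jump}. Finally, for $b\leq1$, H\"older's inequality for traces gives $|\partial_\tau u_\tau(x,y)|\leq\|[H_{h,b},S_x^-]\|\leq C$. So $u_\tau(x,y)\geq c$ on a fixed interval ending at $\beta$, when $x=y$ or $x\sim y$.
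\end{proof}

\subsection{The Lee--Yang property}
We identify lines of $\C^2$ with points of the Riemann sphere. An open disc of the sphere has the form $D=\{[\xi]:\xi^*J\xi>0\}$, with $J$ Hermitian of signature $(1,1)$. The \emph{$D$-gates} are the operators
$$\Pi_x+\kappa(1-\Pi_x)\quad(0\leq\kappa\leq1),\qquad (1-\Pi_x)+g_x\quad(g\in SL_2(\C),\ g^*Jg\geq J).$$

\begin{proposition}[\textbf{Lee--Yang theorem for products of gates}]\label{prop:LY}\mbox{}\\
Let $T(z)$ be defined on a connected open subset of $\C^n$. Assume that it is a locally uniform limit of holomorphic functions whose values are non-zero multiples of finite products of $D$-gates. Then $\Tr T(z)$ either has no zero or vanishes identically.
\end{proposition}

The proof is in Appendix~\ref{app:LY}. Here is a first consequence.

\begin{lemma}[\textbf{Two-magnon bound}]\label{lem:two}\mbox{}\\
Under~\eqref{eq:Hb} we have, for all $x,y,z$ and $0\leq\tau\leq\beta$,
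$$\av{S_z^-\nu_x;y}_\tau\leq4\delta\,u_*,\qquad u_*:=\max\{u_\tau(z,y),u_\tau(x,y)\}.$$
\end{lemma}

\begin{proof}
Take $\xi^*J\xi=\Im(\overline{\xi_1}\xi_2)$. Real matrices of determinant one preserve $J$. We have
$$H_{h,b}=\sum_x\Big(w_x-\frac{h_x+v_x}2\Big)(1-\Pi_x)-\sum_x\Big(bw_x+\frac{h_x+v_x}2\Big)\sigma^z_x+{\rm const},$$
so $e^{-\tau H_{h,b}}$ is a limit of multiples of products of gates. Also, $1+sS_x^-$ is a gate for $\Im s\geq0$, and $1+tS_x^+$ is one for real $t$. For $t_1,t_2>0$, consider
$$Z^{-1}\Tr\big[e^{-(\beta-\tau)H_{h,b}}(1+s_1S_z^-)(1+s_2S_x^-)(1+t_1S_x^+)e^{-\tau H_{h,b}}(1+t_2S_y^+)\big].$$
By conservation of $M$ this equals $1+A_1s_1+A_2s_2+A_3s_1s_2$, with
$$0\leq A_1,A_2\leq t_1\delta+t_2u_*,\qquad A_3=t_1t_2\av{S_z^-\nu_x;y}_\tau\geq0.$$
It has no zero when $\Im s_1,\Im s_2>0$. Setting $s_1=i$ and solving for $s_2$ gives $A_3\leq A_1A_2$, which is the Rayleigh inequality for stable polynomials~\cite{Branden-07}. Take $t_2=\delta$ and let $t_1\downarrow u_*$.
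\end{proof}

\section{The resistor network}\label{sec:network}

We assume~\eqref{eq:Hb} in this section. Split the total field $h_x+v_x+2bw_x$ at each site into finitely many pieces, which we call \emph{ports}. Port $i$ has a site $x(i)$ and a strength $h_i>0$. Given rank-one idempotent $2\times2$ matrices $E_i$, let
$$H(E)=(1+b)H+\sum_ih_i(1-E_i)_{x(i)},\qquad Z(E)=\Tr e^{-\beta H(E)}.$$
We recover $H_{h,b}$ when all the $E_i$ are equal to $|{\up}\rangle\langle{\up}|$. For a real function $f$ on the ports, let $E_i^\theta$ be the orthogonal projection on the direction $(\sin\theta f_i,0,\cos\theta f_i)$, and set
$$\cE(f)=-\frac{d^2}{d\theta^2}\log Z(E^\theta)\Big|_{\theta=0}.$$
We also introduce
$$\omega_y(i)=\frac{h_i\,G(x(i),y)}{m_y},\qquad C_{ij}=\frac\beta2h_ih_j\,G(x(i),x(j)),\qquad c_i=\frac\beta2h_i\,m_{x(i)} .$$

\begin{proposition}[\textbf{Variation of the network}]\label{prop:flow}\mbox{}\\
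Each $\omega_y$ is a probability measure on the ports. Denote by $\bar f_y$ and $\Var_y(f)$ the corresponding mean and variance. Then
\begin{equation}\label{eq:network}
\cE(f)=\frac12\sum_{i,j}C_{ij}(f_i-f_j)^2=\frac12\sum_ic_i\big[(f_i-\bar f_{x(i)})^2+\Var_{x(i)}(f)\big].
\end{equation}
Let $\eps=2\sqrt\delta$. For every port $i$ at a site $y$,
\begin{equation}\label{eq:flow}
\boxed{\frac{\partial\cE(f)}{\partial h_i}=\frac{\beta m_y}2\big[(f_i-\bar f_y)^2+\mathfrak r_y\big],\qquad|\mathfrak r_y|\leq2\eps\Var_y(f),}
\end{equation}
where $\mathfrak r_y$ does not depend on $i$. For every site $z$ that carries a port,
\begin{equation}\label{eq:dm}
|\partial_{h_i}m_z|\leq2\eps\,G(y,z).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Local expansions.} Define the $2\times2$ matrix $\rho=\rho(E)$ by
$$\Tr(\rho k)=Z(E)^{-1}\Tr\big[e^{-\beta H(E)}k_y\big].$$
Since $H$ is invariant under spin rotations, $\rho(gEg^{-1})=g\rho(E)g^{-1}$ for all $g\in SL_2(\C)$. At the base point, $\rho={\rm diag}(\lambda_+,\lambda_-)$ with $\lambda_-=\av{\nu_y}$ and $\lambda_+-\lambda_-=m_y$. Near it we write $E_i=E(s_i,t_i)$, where
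$$E(s,t)=\frac1{1+st}\begin{pmatrix}1&t\\ s&st\end{pmatrix}.$$
The eigenvalues $\lambda_\pm$ of $\rho$, and the spectral projection $E(\hat s,\hat t)$ associated with $\lambda_+$, are holomorphic in $(s,t)$. Let $q=\lambda_-/\lambda_+$ and $\mu=\lambda_+-\lambda_-$. First-order perturbation theory and covariance under rotations about the $z$-axis give
\begin{equation}\label{eq:expand}
\begin{aligned}
\hat s&=\textstyle\sum_i\omega_y(i)s_i+O(3),& q&=q_0+Q(s,t)+O(4),\\
\hat t&=\textstyle\sum_i\omega_y(i)t_i+O(3),& \mu&=m_y+Y(s,t)+O(4).
\end{aligned}
\end{equation}
Here $Q$ and $Y$ are bilinear, $O(n)$ denotes terms of order $n$, and $q_0\leq2\delta$. By covariance, $\hat s=s$ when $s_i\equiv s$ and $t_i\equiv0$. Hence $\sum_i\omega_y(i)=1$.

For a port $i$ at $y$ we have
\begin{equation}\label{eq:port}
\Tr\rho(1-E_i)=\lambda_-+\mu\,\frac{(s_i-\hat s)(t_i-\hat t)}{(1+s_it_i)(1+\hat s\hat t)} .
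\end{equation}
The tilt $E^\theta$ corresponds to $s_i=t_i=\tan(\theta f_i/2)$. Differentiating $\log Z$ with respect to each angle and using~\eqref{eq:port}, we find $\cE(f)=\sum_ic_if_i(f_i-\bar f_{x(i)})$. This is~\eqref{eq:network}. Moreover $\partial_{h_i}\log Z=-\beta\Tr\rho(1-E_i)$. So~\eqref{eq:flow} holds with $\mathfrak r_y=2\lambda_-''/m_y$, where primes denote $\theta$-derivatives at $0$. We must show that
\begin{equation}\label{eq:key}
|\lambda_-''|\leq\eps\,m_y\Var_y(f).
\end{equation}
A global rotation does not change $\lambda_\pm$, so we may assume that $\bar f_y=0$.

\smallskip
\emph{Two functions with positive real part.} Let $\xi_i$ and $\eta_i$ be the range and the kernel of $E_i$. Suppose that a disc $D$ contains every $\xi_i$ and that no $\eta_i$ lies in $\overline D$. Then $g=e^{\tau(E_i-1/2)}$ satisfies $g^*Jg\geq J$ for $\tau\geq0$. Indeed, we may choose a basis in which $J=\sigma^z$ and $E_i=E(s,0)$ with $|s|<1$, and then
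$$J(E_i-\tfrac12)+(E_i-\tfrac12)^*J=\begin{pmatrix}1&-\bar s\\-s&1\end{pmatrix}\geq0.$$
Up to a constant,
$$H(E)=\sum_x\Big(w_x-\frac{h_x+v_x}2\Big)(1-\Pi_x)-\sum_ih_i(E_i-\tfrac12)_{x(i)}.$$
Hence Proposition~\ref{prop:LY} applies to $e^{-\beta H(E)}$, and $Z(E)\neq0$. If $F$ is another idempotent of the same kind, then $F_y=\lim_{\tau\to\infty}e^{-\tau/2}e^{\tau(F-1/2)_y}$. Therefore $\Tr(\rho F)\neq0$ as well.

Choose an affine coordinate $\zeta$ on the sphere in which $\up$ and $\dn$ are real points $\xi_0>0>\eta_0$ with $\xi_0-\eta_0=1$. We require that the ratio of the second to the first spin component be $(\zeta-\xi_0)/(\zeta-\eta_0)$. Let $D=\{\Re\zeta>0\}$.

For $z\in D$, let $\Phi_1(\xi,\eta,z)$ be the image of $z$ under the M\"obius action of $\rho$. It is well defined and lies in $\overline D$, because $\Tr(\rho F)\neq0$ whenever $F$ has range $z$ and kernel outside $\overline D$. By the open mapping theorem, it lies in $D$.

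Let $K$ be the nilpotent matrix for which $1+\alpha K$ acts as $\zeta\mapsto\zeta+\alpha$. Then $1+\alpha K_y$ is a gate for $\Re\alpha\geq0$, so $1+\alpha\Tr(\rho K)\neq0$ for $\Re\alpha>0$. This means that $\Re\Tr(\rho K)\geq0$. Near the base point $\Tr(\rho K)=\mu/(\hat\xi-\hat\eta)$, where $\hat\xi$ and $\hat\eta$ are the eigenlines of $\rho$ for $\lambda_+$ and $\lambda_-$. By the open mapping theorem again, $\Phi_2=1/\Tr(\rho K)$ is holomorphic with positive real part.

Both functions are defined for $\Re\xi_i>0>\Re\eta_i$ and $\Re z>0$. By covariance, they are homogeneous of degree one under positive dilations.

\smallskip
\emph{Concavity.} Julia's lemma states that if $\Psi$ is holomorphic with $\Re\Psi\geq0$ on the right half-plane, then $\Re\Psi(\zeta)\geq a\Re\zeta$, where $a=\lim_{\zeta\to+\infty}\Psi(\zeta)/\zeta$. Let $\mathbf x$ be the base point, with $z\in(0,\xi_0)$, and let $\mathbf y$ be a real vector. We apply the lemma to $\Psi(\zeta)=\Phi_j(\zeta\mathbf x+i\mathbf y)$. By homogeneity $a=\Phi_j(\mathbf x)$, hence
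$$\Re\Phi_j(\mathbf x+i\mathbf y)\geq\Phi_j(\mathbf x).$$
Consequently, the second-order Taylor term of $\Phi_j$ in any real direction has non-positive real part. This is a form of G\aa rding's concavity~\cite{Garding-59}.

Take the direction $\xi_i=\xi_0+f_i$, $\eta_i=\eta_0-g_i$, with $g=\pm f$ and $z$ fixed. Let $V=\Var_y(f)$. Then $s_i=f_i/(1+f_i)$ and $t_i=-g_i/(1+g_i)$. By~\eqref{eq:expand}, up to terms of third order,
$$\hat\xi=\xi_0-V,\qquad\hat\eta=\eta_0+V,\qquad q=q_0\mp Q(f,f),\qquad\mu=m_y\mp Y(f,f).$$
The numbers $Q(f,f)=2q''$ and $Y(f,f)=2\mu''$ are real, since $H(E^\theta)$ is self-adjoint. We have
$$\Phi_1=\frac{\hat\xi+q\alpha\hat\eta}{1+q\alpha},\qquad\alpha=\frac{\hat\xi-z}{z-\hat\eta}.$$
At the base point, the derivatives of $\Phi_1$ with respect to $\hat\xi$, $\hat\eta$ and $q$ are $(1+q_0\alpha)^{-2}$ times $1-q_0$, $-q_0(1-q_0)\alpha^2$ and $-\alpha$, respectively. Concavity thus gives
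$$\alpha\,|Q(f,f)|\leq(1-q_0)(1+q_0\alpha^2)V.$$
Any $\alpha>0$ is obtained for a suitable choice of $\eta_0$ and $z$. Optimizing, we get $|q''|\leq(1-q_0)\sqrt{q_0}\,V$. In the same way, $\Phi_2=(\hat\xi-\hat\eta)/\mu$ gives $|\mu''|\leq m_yV$. Since $\lambda_-=\mu q/(1-q)$ and $q'=\mu'=0$,
$$|\lambda_-''|\leq\frac{\sqrt{q_0}+q_0}{1-q_0}\,m_yV\leq\eps\,m_yV,$$
which is~\eqref{eq:key}.

\smallskip
\emph{Proof of~\eqref{eq:dm}.} Split a port $j$ at $z$ into two equal halves. Take $f=\pm1$ on these and $f=0$ elsewhere, so that $\Var_y(f)=\omega_y(j)$. The tilt adds $\frac12h_j(1-\cos\theta)\sigma_z^z$ to the Hamiltonian, and $\lambda_-$ remains equal to $\av{\nu_y}$. By the symmetry of the second derivatives of $\log Z$, we get $\lambda_-''=\frac12h_j\,\partial_{h_i}m_z$. We conclude by~\eqref{eq:key}.
\end{proof}

\section{An infrared bound}\label{sec:IR}

\begin{proposition}[\textbf{Infrared bound}]\label{prop:IR}\mbox{}\\
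Let $0\leq b\leq1$ and assume~\eqref{eq:Hb}. Let $\ell$ be the uniform probability measure on $B=B_R(o)$, with $\sqrt{\tau_0}\leq R\leq\beta$. Then, for all $h\in[0,h_0]^X$,
$$\boxed{G(\ell,\ell)\leq CR^{2-d}.}$$
\end{proposition}

\begin{proof}
We declare some ports \emph{free} and consider only functions $f$ that vanish on the others. For a linear functional $\psi$ on the free ports, let
$$\|\psi\|^2=\sup_f\big(2\psi(f)-\cE(f)\big).$$
In the networks below, Lemma~\ref{lem:RP} shows that each free port is linked to a non-free one by a chain of positive conductances. So $\|\cdot\|$ is a norm. The maximizer $f$ satisfies $c_i(f_i-\bar f_{x(i)})=\psi_i$ and $\cE(f)=\|\psi\|^2$. When a strength varies, the derivative of $\|\psi\|^2$ is minus that of $\cE(f)$ at fixed $f$. We will use that $\beta^{C\eps}\to1$.

\smallskip
\emph{Shrinking the auxiliary field.} Let $|x|_*=\max\{1,{\rm dist}(x,\{0,o\})\}$. For $\varrho>0$ set
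$$h_x^\varrho=h_x+g_x^\varrho(h_0-h_x),\qquad g^\varrho_x=\begin{cases}1&\text{if }x\in B,\\ \min\{1,(2\varrho/|x|_*)^{d+1}\}&\text{otherwise.}\end{cases}$$
We consider $H_{h^\varrho,b}$ with one free port of strength $h_x^\varrho$ at each site. The fields $v$ and $2bw$ are non-free ports. Denote the norm by $\|\cdot\|_\varrho$.

We have $0\leq\varrho\,\partial_\varrho h^\varrho_x\leq(d+1)h^\varrho_x$. Suppose that $\psi$ is supported on ports whose strength is not varying. Then $f_x=\bar f_x$ on all the varying ports, so~\eqref{eq:flow} and~\eqref{eq:network} give
\begin{equation}\label{eq:logder}
\big|\varrho\,\partial_\varrho\|\psi\|^2_\varrho\big|\leq2(d+1)\eps\sum_xc_x\Var_x(f)\leq4(d+1)\eps\,\|\psi\|^2_\varrho .
\end{equation}

Let $\psi_\varrho$ be the difference of the uniform probability measures on $B_\varrho(o)$ and $B_\varrho(0)$. On $B_{2\varrho}(o)\cup B_{2\varrho}(0)$ we have $h^\varrho=h_0$. By Lemma~\ref{lem:RP}, the conductances there are at least $c\beta$ along the edges of $\sim$. For $\varrho\geq2R$, the Poincar\'e inequality on cubes therefore gives
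$$\|\psi_\varrho-\psi_{\varrho/2}\|_\varrho^2\leq C\beta^{-1}\varrho^{2-d}.$$
Applying~\eqref{eq:logder} to $\psi_{\varrho/2}$ on $[\varrho/2,\varrho]$, we obtain
$$\|\psi_{\varrho/2}\|_{\varrho/2}\leq2^{2(d+1)\eps}\Big(\|\psi_\varrho\|_\varrho+C\beta^{-1/2}\varrho^{1-d/2}\Big).$$
We have $\psi_\varrho=0$ for $\varrho\geq L$. Since $d\geq3$ and $\eps$ is small, iteration over $\varrho=2^jR$ yields a convergent geometric series, and $\|\psi_R\|_R^2\leq C\beta^{-1}R^{2-d}$.

Each free port in $B_R(0)$ is linked to the non-free port $v$ at the same site, with conductance at least $c\beta$. So the uniform measure on $B_R(0)$ has squared norm at most $C\beta^{-1}R^{-d}$, and $\|\ell\|^2_R\leq C\beta^{-1}R^{2-d}$. Using~\eqref{eq:logder} once more, for $\ell$ and $\varrho\in[1/\beta,R]$, we get
\begin{equation}\label{eq:stage2}
\|\ell\|_{1/\beta}^2\leq C\beta^{-1}R^{2-d}.
\end{equation}
At this point $\sum_{x\notin B}|h_x^{1/\beta}-h_x|\leq C\beta^{-d-1}$.

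\smallskip
\emph{Removing the field on $B$.} We keep $h^{1/\beta}$ outside $B$. At each $x\in B$ we replace $h_0$ by a free port of strength $t\in(0,h_0]$ and a non-free port of strength $(1-t/h_0)h_x$. All other ports are now non-free. This can only decrease $\|\ell\|$, so~\eqref{eq:stage2} still holds at $t=h_0$.

Indices now run over the free ports, which we identify with $B$. Let
$$e_x=\ell_x/c_x,\qquad W_x=\sum_{y\in B}\omega_x(y)\leq1.$$
The maximizer is $f=e+\bar f$. The matrix $(\omega_x(y))_{x,y\in B}$ is non-negative with spectral radius less than one, hence $\bar f\geq0$. We study
$$\Theta(t):=\|\ell\|^2-\sum_x\frac{\ell_x^2}{c_x}=\sum_xc_xe_x\bar f_x\geq\sum_{x,y}C_{xy}e_xe_y\geq\frac2\beta\,G(\ell,\ell).$$
Since $e_x/e_y=m_y/m_x\leq2$, we have
$$\sum_xc_xW_xe_x^2=\sum_{x,y}C_{xy}e_x^2\leq2\Theta.$$
By the symmetry of $C_{xy}$ and $W_x\leq1$,
$$\sum_xc_x\Var_x(f)=\sum_xc_x\big(W_xf_x^2-\bar f_x^2\big)\leq\sum_xc_xW_xe_x^2+2\Theta\leq4\Theta.$$

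The non-free ports on $B$ weaken as $t$ increases, so~\eqref{eq:flow} gives
$$t\,\partial_t\|\ell\|^2\geq-\sum_xc_x\big(e_x^2+2\eps\Var_x(f)\big).$$
By~\eqref{eq:dm}, $|t\,\partial_t\log m_x|\leq2\eps W_x$. Hence
$$-t\,\partial_t\sum_x\frac{\ell_x^2}{c_x}\geq\sum_xc_xe_x^2\,(1-2\eps W_x).$$
The main terms cancel, and we are left with $t\,\partial_t\Theta\geq-12\eps\Theta$. Therefore $\Theta(\beta^{-2d})\leq C\Theta(h_0)\leq C\beta^{-1}R^{2-d}$.

This proves the claim for a Hamiltonian which differs from $H_{h,b}$ by at most $C\beta^{-d}$ in norm. By Duhamel's formula, such a perturbation changes $G(x,y)$ by at most $C\beta^{2-d}\leq CR^{2-d}$.
\end{proof}

\section{Flat-band ferromagnetism: proofs}\label{sec:proof}

We first derive an approximate heat equation for a magnon (Step 1). Running it for a time $\tau_0$ proves~\eqref{eq:Hb} (Step 2). Running it several times around the imaginary-time circle gives the magnon density (Step 3). Step 4 concludes.

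\subsubsection*{\bf Step 1: propagation of a magnon}
Let $p_s$ be the law at time $s$ of the random walk which starts at a site $o$ and jumps from $z$ to $x$ at rate $2w_x|\gamma_{xz}|^2$. The total rate is $2$, and the walk is reversible with respect to $w$. Set
$$\tilde p_s=p_s/w,\qquad g_s(x)=\sum_z|\gamma_{xz}|\,|\tilde p_s(x)-\tilde p_s(z)|.$$
For $s\leq\beta^2$ we have the standard estimates
\begin{equation}\label{eq:heat}
p_s+\sqrt{1+s}\,g_s\leq C\pi_s,\qquad\pi_s(x):=(1+s)^{-d/2}e^{-c|x-o|/\sqrt{1+s}}.
\end{equation}
Moreover, as $s\to\infty$ with $|x-o|=o(\sqrt s)$,
\begin{equation}\label{eq:LCLT}
\tilde p_s(x)=c_P\,s^{-d/2}(1+o(1)),\qquad c_P:=\frac{(4\pi)^{-d/2}}{r\sqrt{\det\cD}}.
\end{equation}
Both are recalled in Appendix~\ref{app:RW}.

\begin{lemma}[\textbf{Approximate heat equation}]\label{lem:heat}\mbox{}\\
Assume~\eqref{eq:Hb}, and let $s=\tau+{\rm const}\geq0$. Then
$$\frac d{d\tau}u_\tau(p_s,y)=2b\,u_\tau(p_s,y)+\sum_{x,z}(h_x+v_x)|\gamma_{xz}|^2p_s(z)\,u_\tau(x,y)+\mathcal R,$$
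where $|\mathcal R|\leq C\sqrt\delta\,u_\tau(g_s,y)$.
\end{lemma}

\begin{proof}
We have $\partial_\tau\av{A;y}_\tau=\av{[H_{h,b},A];y}_\tau$ and $[\cN,S_z^-]=2S_z^-$. From $n_xa_z^\dagger=a_z^\dagger n_x+\gamma_{xz}a_x^\dagger$ we get
$$[n_x^\sharp,S_z^-]=|\gamma_{xz}|^2S_x^-+\overline{\gamma_{xz}}\;a_z^\dagger n_x\otimes\overline{a_x^\dagger}+\gamma_{xz}\;a_x^\dagger\otimes\overline{a_z^\dagger n_x}.$$
We insert this in~\eqref{eq:Htensor} and sum against $p_s(z)=w_z\tilde p_s(z)$. The first term, together with $[\cN,S^-_z]$ and $\partial_sp_s$, gives the explicit terms of the statement.

In the other two terms we may replace $\tilde p_s(z)$ by $\tilde p_s(z)-\tilde p_s(x)$, because $\sum_zw_z\overline{\gamma_{xz}}\,a_z^\dagger n_x=a_x^\dagger n_x=0$. By Lemmas~\ref{lem:RP} and~\ref{lem:two},
$$\big|\av{a_z^\dagger n_x\otimes\overline{a_x^\dagger};y}_\tau\big|\leq\av{S_z^-\nu_x;y}_\tau^{1/2}\,u_\tau(x,y)^{1/2}\leq2\sqrt\delta\,\big(u_\tau(z,y)+u_\tau(x,y)\big).$$
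The last term is the complex conjugate of this one. Summing over $x$ and $z$ gives the bound on $\mathcal R$.
\end{proof}

We record two more consequences of~\eqref{eq:Hb}. For $\tau_0\leq s\leq\beta^2$,
\begin{equation}\label{eq:pi}
\sup_{0\leq\tau\leq\beta}u_\tau(\pi_s,\pi_s)\leq C\delta,\qquad\text{and}\qquad G(\pi_s,\pi_s)\leq Cs^{1-d/2}\ \text{ if }b\leq1.
\end{equation}
By convexity, the first bound need only be checked at $\tau=0$ and $\tau=\beta$. There it follows from~\eqref{eq:short}, \eqref{eq:jump} and $s^{-d/2}\leq\delta$. For the second, we bound $\pi_s$ by a positive combination, of bounded total mass, of uniform measures on cubes of radius $\sqrt s$. We then use Proposition~\ref{prop:IR} and the triangle inequality for $G^{1/2}$.

\subsubsection*{\bf Step 2: closing the bootstrap}
Assume~\eqref{eq:Hb}. The sum over $x,z$ in Lemma~\ref{lem:heat} is non-negative. Using~\eqref{eq:short} and~\eqref{eq:heat} for the remainder, we get for all $\tau\in[\tau_0,2\tau_0]$
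$$\av{\nu_o}=u_0(o,o)\leq e^{-2b\tau}u_\tau(p_\tau,o)+C\delta^{3/2}\sqrt{\tau_0}.$$
The last term is $o(\delta)$, since $\delta\tau_0\to0$ for $d\geq3$.

If $b\geq1$, the first term is at most $2\delta e^{-2\tau_0}$. If $b\leq1$, then~\eqref{eq:pi} provides $\tau\in[\tau_0,2\tau_0]$ with $u_\tau(\pi_{2\tau_0},\pi_{2\tau_0})\leq C\tau_0^{-d/2}$. By Cauchy--Schwarz,
$$u_\tau(p_\tau,o)\leq C\big(\tau_0^{-d/2}\delta\big)^{1/2}=C\delta\,\beta^{-1/400}.$$

Thus, for $\beta$ large, \eqref{eq:Hb} implies the same bound with $\delta/2$ in place of $\delta$. For fixed $\beta$ and $L$, the maximum of $\av{\nu_x}$ over $x$ and $h$ is a continuous function of $b$. It tends to $0$ as $b\to\infty$, and we have just seen that it never equals $\delta$. Hence \eqref{eq:Hb} holds for all $b\geq0$.

\subsubsection*{\bf Step 3: the density of magnons}
From now on $h=0$ and $0\leq b\leq1$. We claim that, uniformly in $b$ and for all $o$ far enough from the origin (depending on $\beta$ only),
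\begin{equation}\label{eq:density}
\av{\nu_o}=c_P\,\beta^{-d/2}\sum_{j\geq1}\frac{e^{-2b\beta j}}{j^{d/2}}+o(\beta^{-d/2}).
\end{equation}
We only use times $s\leq\beta^2$. By~\eqref{eq:heat}, the contribution of $v$ in Lemma~\ref{lem:heat} is then as small as we like for such $o$, and we omit it.

Apply the lemma on $[0,\tau_0]$. Exchange the two arguments of $u_{\tau_0}$, and apply it again on $[\tau_0,2\tau_0]$. This gives
$$\av{\nu_o}=F(2\tau_0)+O\big(\delta^{3/2}\sqrt{\tau_0}\big),\qquad F(t):=e^{-2bt}\,u_{t\bmod\beta}(p_{t-\tau_0},p_{\tau_0}).$$
Let $n=\lceil\beta^{1/10}\rceil$ and $2\tau_0\leq t\leq(n+1)\beta$. Between consecutive multiples of $\beta$, the lemma, \eqref{eq:heat}, \eqref{eq:pi} and Cauchy--Schwarz give $|F'(t)|\leq C\delta^{3/2}t^{-1/2}$. The total error from these intervals is
$$O\big(\delta^{3/2}\sqrt{n\beta}\big)=o(\beta^{-d/2}).$$
At $t=j\beta$, by~\eqref{eq:jump}, the function $F$ drops by
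$$e^{-2b\beta j}\sum_{y,z}p_{\tau_0}(y)\,\tilde p_{j\beta-\tau_0}(z)\,w_z\big(|\gamma_{yz}|^2+O(|\gamma_{yz}|\sqrt\delta)\big).$$
We have $\sum_zw_z|\gamma_{yz}|^2=1$ and $\tau_0=o(\beta)$. By~\eqref{eq:heat} and~\eqref{eq:LCLT}, the drop is therefore $e^{-2b\beta j}c_P(j\beta)^{-d/2}(1+o(1))$, uniformly in $j$.

Finally, both bounds in~\eqref{eq:pi} and Cauchy--Schwarz provide a time $t\in(n\beta,(n+1)\beta)$ such that
$$0\leq F(t)\leq C\big(\beta^{-1}(n\beta)^{1-d/2}\,\delta\big)^{1/2}=o(\beta^{-d/2}).$$
Adding up these contributions proves~\eqref{eq:density}.

\subsubsection*{\bf Step 4: thermodynamics and long-range order}
The pinning term $V=\sum_xv_x\nu_x$ is bounded uniformly in $L$, so it does not affect the pressure. By convexity, wherever the pressure has a derivative, this derivative can be computed as a limit of expectations in the pinned state.

In view of~\eqref{eq:N}, it remains to show that $\av H$ is negligible. For $t\in[\beta/2,\beta]$ consider the convex function
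$$\Lambda(t)=\lim_{L\to\infty}\frac1N\log\Tr\exp\Big(-\beta\cN+2t\sum_xw_x\nu_x\Big).$$
The exponent is $-t(H+b\cN)$, with $bt=\beta-t$. So~\eqref{eq:density}, at inverse temperature $t$, gives for almost every $t$
$$\Lambda'(t)\leq C\beta^{-d/2}e^{-2(\beta-t)}+o(\beta^{-d/2}).$$
Since $H\geq0$, we have $\Lambda(\beta/2)\leq2e^{-\beta/2}$. Hence $\cP(\beta,0)=\Lambda(\beta)=o(\beta^{1-d/2})$.

The polarized state has zero energy, so $Z\geq1$. By convexity in $\beta$,
$$\av H\leq\av{H_{0,b}}\leq\frac2\beta\log\Tr e^{-\beta H_{0,b}/2}\leq\frac2\beta\log\Tr e^{-\beta H/2}.$$
For large $L$ the right side is $N\,o(\beta^{-d/2})$, uniformly in $b$. From~\eqref{eq:N}, \eqref{eq:density} and $\sum_xw_x=N$, we conclude that
\begin{equation}\label{eq:final}
\frac{\av\cN}N=2c_P\,\beta^{-d/2}\sum_{j\geq1}\frac{e^{-2b\beta j}}{j^{d/2}}+o(\beta^{-d/2})
\end{equation}
for large $L$, uniformly in $b\in[0,1]$. For almost every $b$, the left side converges to $1-\beta^{-1}\partial_b\cP(\beta,b)$. Letting $b\downarrow0$ gives~\eqref{eq:Bloch}, and in particular $m(\beta)>0$ for large $\beta$.

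Now take $b=0$ in~\eqref{eq:final}. As $\cN\geq0$, the event $M\geq N/2$ has probability at least $1/2$ in the Gibbs state of $H+V$. The operator $M$ commutes with $H$ and $V$, and $0\leq V\leq C\beta^d$. Comparing the traces in each eigenspace of $M$, the same event has probability at least $\frac12e^{-C\beta^{d+1}}$ in the Gibbs state of $H$, uniformly in $L$. This proves long-range order and concludes the proof of Theorem~\ref{thm:main}.\qed

\appendix

\section{The Lee--Yang theorem}\label{app:LY}

Here we prove Proposition~\ref{prop:LY}. After a global conjugation we may take $J=\sigma^z$, and we also write $J$ for $1\otimes\sigma^z$ on $\gh\otimes\C^2$. Let $\cS$ be the open set of invertible operators $A$ with $A^*JA>J$.

The set $\cS$ is connected. Indeed, split $\eta=A\xi$ into its spin components. The map $(\eta_\up,\xi_\dn)\mapsto(\xi_\up,\eta_\dn)$ identifies $\cS$ with the set of strict contractions whose two diagonal blocks are invertible. This is a ball minus a complex hypersurface.

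Let $\Gamma(A)=\bigoplus_n\wedge^nA$, and let $\Omega$ be the state with all up orbitals filled and no down electron. For $a>1$ put $A_a=a^J\in\cS$. Then $a^{-N}\Gamma(A_a)\to|\Omega\rangle\langle\Omega|$ as $a\to\infty$. We call an operator $T$ \emph{good} if
$$\av{\Omega,T\Omega}\neq0\qquad\text{and}\qquad\Tr\big[T\,\Gamma(A)\big]\neq0\quad\text{for all }A\in\cS.$$
The identity is good, because $\Tr\Gamma(A)=\det(1+A)$ and no $A\in\cS$ has an eigenvalue of modulus one. We show that goodness is preserved under right multiplication by a gate.

A gate of the second kind equals $\Gamma(A')$ with $A'=1+|\phi_x\rangle\langle\phi_x|\otimes(g-1)$. We have $A'\cS\subset\cS$, which gives the condition on traces. The function
$$A\mapsto\av{\Omega,T\Gamma(A)\Omega}=\lim_{a\to\infty}a^{-N}\Tr\big[T\Gamma(AA_a)\big]$$
does not vanish at $A=A_2$. By Hurwitz's theorem it has no zero in $\cS$. Taking $A=A'A_2$ gives $\av{\Omega,T\Gamma(A')\Omega}\neq0$.

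A gate of the first kind fixes $\Omega$. To check the traces we use a contraction in the spirit of~\cite{Asano-70}. For $0<|z|\leq1$, insert the gate of the second kind with $g={\rm diag}(1/z,z)$. For $A\in\cS$ we obtain
$$z\Tr\big[T\big((1-\Pi_x)+g_x\big)\Gamma(A)\big]=\alpha_0+\alpha_1z+\alpha_2z^2\neq0.$$
The coefficient $\alpha_0(A)$ is a limit of zero-free functions of $A$. It is not identically zero, since $a^{-N}\alpha_0(A_a)\to\av{\Omega,T\Omega}$. So it has no zero, and the polynomial equals $\alpha_0(1-z_1z)(1-z_2z)$ with $|z_1|,|z_2|<1$. Therefore
\begin{multline*}
\Tr\big[T\big(\Pi_x+\kappa(1-\Pi_x)\big)\Gamma(A)\big]=\alpha_0+\kappa\alpha_1+\alpha_2\\
=\frac{\alpha_0}2\Big[(1+\kappa)(1-z_1)(1-z_2)+(1-\kappa)(1+z_1)(1+z_2)\Big].
\end{multline*}
This is not zero. Indeed, the two numbers $(1-z_j)/(1+z_j)$ have positive real parts, so their product does not lie in $(-\infty,0]$.

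Hence every product of gates is good. The proposition follows from Hurwitz's theorem, on taking $A=A_a$ with $a\downarrow1$.\qed

\section{Estimates on the random walk}\label{app:RW}

On the infinite lattice, $\tilde p_s$ evolves by $e^{-s\mathcal L}$. The operator $\mathcal L$ is self-adjoint on $\ell^2(w)$, with quadratic form $\sum_{x,y}|P(x,y)|^2|f_x-f_y|^2$. By (A1), its Bloch matrices $\mathcal L(k)$ are analytic in a complex strip.

By (A2), $\mathcal L(k)$ is positive definite for real $k\neq0$ in the Brillouin zone, and $\mathcal L(0)$ has a simple kernel consisting of the constants. Second-order perturbation theory shows that the lowest eigenvalue near $k=0$ is $k\cdot\cD k+O(|k|^3)$, with $\cD$ as in~\eqref{eq:D}. The corresponding eigenvector is $1+O(|k|)$. Fourier inversion then gives~\eqref{eq:LCLT}.

For real $k'$ with $|k'|\leq c(1+s)^{-1/2}$, the same facts give
$$\|e^{-s\mathcal L(k+ik')}\|\leq Ce^{-cs|k|^2}.$$
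Shifting the contour yields $p_s\leq C\pi_s$. Taking the difference between neighbouring sites produces a factor $O(|k|+|k'|)$ in the contribution of the lowest eigenvalue, while the rest is exponentially small in $s$. Summing along paths and using (A1) gives the bound on $g_s$, after decreasing $c$.

On the torus we sum over the periodic images. The rates and the weights differ from the periodized ones by $O(e^{-c'L})$. For $s\leq\beta^2$ and $L$ large, this error is absorbed by taking the constant $c$ in $\pi_s$ small enough.\qed

\end{document}
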